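\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}

\title{The Homology of the Stack of Coherent Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moduli stack of all coherent sheaves on a complex projective scheme $X$ of any dimension. For sheaves of dimension $d\ge1$, we show that the integral homology of every fiber of the Hilbert--Chow map is a localization of the homology of the stack of sheaves of smaller dimension. It follows that the group-completed filtration by dimension of support has Lawson's cycle spaces as its layers. We compute the rational cohomology ring, in terms of Chow varieties, for one-dimensional sheaves on any smooth projective variety and for all sheaves on $\PP^n$. In the last section we prove that, for smooth $X$, the stack of sheaves of any fixed positive rank already has the homotopy type of semi-topological $K$-theory.
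\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: Matrix points over function fields}
Let $X$ be a projective scheme over $\C$, with a very ample line bundle $\sO(1)$. A sheaf of length $m$ on $X$, together with a basis of its sections, is an $m$-by-$m$ matrix point of $X$. Asvin G, Huang, Jiang and Wei computed the cohomology of the space of matrix points by working over $\Sym^mX$. For the stacks $\Coh_m(X)$ of sheaves of length $m$, their result \cite[\S1.5]{GHJW} says that direct sum induces a ring isomorphism
\begin{equation}\label{eq:points}
\Sym H_*(X\times B\Gm,\Q)\xrightarrow{\ \sim\ }\bigoplus_{m\ge0}H_*(\Coh_m(X),\Q).
\end{equation}
Here $\Sym$ denotes the free graded-commutative algebra.

Sheaves of finite length are the bottom layer of the stack $\Coh(X)$ of all coherent sheaves. In this paper we treat the other layers. A sheaf with $d$-dimensional support becomes, generically and after a finite projection of its support to $\PP^d$, a matrix point over the function field of $\PP^d$. For $d\ge1$ the space of nonzero rational functions is contractible. One may therefore hope that such a matrix point carries no topology beyond its cycle of eigenvalues. We show that this is so, although the stacks involved are in general singular, reducible and not of finite type.

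\subsection{A Cycle-theoretic Counterpart of $\Coh(X)$}
Let $\M_d$ be the homotopy type of the stack of sheaves of dimension at most $d$. Direct sum makes it an $E_\infty$-monoid, and we write $G_d$ for its group completion. Let $\Chow_d(X)=\coprod_e\Chow_{d,e}(X)$ be the topological monoid of effective $d$-cycles, graded by degree. Its group completion $\cZ_d$ is Lawson's cycle space, whose homotopy groups are the Lawson homology groups $L_dH_{2d+i}(X)$ \cite{Law,Fri}. Taking fundamental cycles gives the Hilbert--Chow map
\[
p\colon\M_d\to\Chow_d(X).
\]
It induces a map from $\M_d$ to the homotopy fiber product
\[
\sigma\colon\M_d\to\Chow_d(X)\times^h_{\cZ_d}G_d .
\]

For an effective $d$-cycle $z$, let $\N_z$ be the homotopy type of the stack of sheaves of dimension at most $d$ with $d$-cycle $z$. It is a module over $\N_0=\M_{d-1}$. Let $\Sigma_z\subset\pi_0\M_{d-1}$ be the submonoid of classes of sheaves supported inside the support of $z$. We call $z$ \emph{big} if every element of the monoid $\pi_0\M_{d-1}$ divides an element of $\Sigma_z$.

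\begin{example}
Nonzero one-cycles on a connected scheme, nonzero cycles on $\PP^n$, and ample divisors on a smooth variety are big (Lemma~\ref{lem:big}). The cycle $\PP^2\times\{0\}$ on $\PP^2\times\PP^1$ is not, because no curve on it has positive degree over $\PP^1$.
\end{example}

\subsection{Main Results}
Our main theorem computes the homology of every fiber of $p$. It makes no assumption on the singularities of $X$ or of $z$.

\begin{theorem}\label{thm:fibers}
Let $d\ge1$, and let $z=\sum m_iZ_i$ be an effective $d$-cycle on $X$. Adding the sheaf $\bigoplus_i\sO_{Z_i}^{\oplus m_i}$ induces an isomorphism of $H_*(\M_{d-1},\Z)$-modules
\[
H_*(\M_{d-1},\Z)[\Sigma_z^{-1}]\xrightarrow{\ \sim\ }H_*(\N_z,\Z).
\]
\end{theorem}

In contrast with the case $d=0$, the answer does not depend on the multiplicities $m_i>0$. The fibers assemble as follows.

\begin{theorem}\label{thm:global}
Let $d\ge1$.
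\begin{enumerate}
\item $G_{d-1}\to G_d\to\cZ_d$ is a cofiber sequence of connective spectra.
\item Let $C$ be a union of connected components of $\Chow_d(X)$ consisting of big cycles. Then $\sigma\colon p^{-1}(C)\to C\times^h_{\cZ_d}G_d$ is an isomorphism on integral homology.
\end{enumerate}
\end{theorem}

When $X$ is smooth, the \emph{tautological classes} are the positive degree K\"unneth components of the Chern character of the universal sheaf. Write $b_j=b_j(X)$ and $P_u(Y)=\sum_i\dim H^i(Y,\Q)(-u)^i$. Let $\Coh_P(X)$ be the stack of all sheaves with Hilbert polynomial $P$.

\begin{theorem}\label{thm:betti}
Let $X$ be smooth and connected of dimension $n$. Let $P$ be an integer-valued polynomial of degree $d$, where $1\le d\le n$, with leading coefficient $e/d!>0$. Suppose that $d=1$ or $X=\PP^n$. Then $H^*(\Coh_P(X),\Q)$ is a free graded-commutative algebra over $H^*(\Chow_{d,e}(X),\Q)$ on tautological classes. Its Poincar\'e series is
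\begin{align*}
&P_u(\Chow_{1,e}(X))\prod_{\substack{i,j\ge0\\(i,j)\ne(0,0)}}\Big(\frac1{1-u^{2i+j}}\Big)^{(-1)^jb_j}&&\text{if }d=1,\\
&P_u(\Chow_{d,e}(\PP^n))\prod_{j=0}^n\ \prod_{a\ge\max(1,\,j-d+1)}\frac1{1-u^{2a}}&&\text{if }X=\PP^n.
\end{align*}
\end{theorem}

\subsection{A Homotopical Version}
In positive rank the Chow variety is a point, and we obtain the homotopy type itself. Let $K^{\rm sst}(X)$ denote the semi-topological $K$-theory space of Friedlander and Walker.

\begin{theorem}\label{thm:rank}
Let $X$ be integral of dimension $n\ge1$, and let $r\ge1$. The stack of all coherent sheaves of rank $r$ on $X$ is weakly equivalent to the union of the components of rank $r$ in $G_n$. If $X$ is smooth, then $G_n\simeq K^{\rm sst}(X)$.
\end{theorem}

No stabilization in the rank or in the Chern classes is involved, and $r=1$ is allowed.

\begin{example}
If $P$ is the Hilbert polynomial of a sheaf of positive rank on $\PP^n$, then $\Coh_P(\PP^n)\simeq BU^{n+1}$. In particular its integral cohomology is a polynomial ring. On a smooth projective surface, each component of positive rank has rational cohomology freely generated by tautological classes, with Poincar\'e series
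\[
\prod_{i\ge1}\frac{(1-u^{2i-1})^{b_1+b_3}}{(1-u^{2i})^{2+b_2}}.
\]
Together with Theorem~\ref{thm:betti} and \eqref{eq:points}, this covers all coherent sheaves on all smooth projective surfaces.
\end{example}

\subsection{Context and Related Works}
For a smooth curve, the cohomology of $\Coh(X)$ was computed by Heinloth \cite{Hei}, building on Atiyah and Bott \cite{AB}. There the stack is smooth. In higher dimension, besides \cite{GHJW}, the closest result concerns the stack of perfect complexes. Gross \cite{Gro}, using \cite{Bla,AH}, identified its homotopy type with $K^{\rm sst}(X)$. He deduced that its cohomology is freely generated by tautological classes for surfaces and some other varieties. That stack is group-like from the outset. Theorem~\ref{thm:rank} says that the open substack of sheaves of rank $r\ge1$ has the same homotopy type as the whole stack of complexes of rank $r$.

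Friedlander, Haesemeyer and Walker \cite{FHW} constructed a spectral sequence from morphic cohomology to $K^{\rm sst}_*$, starting from the motivic spectral sequence. Theorem~\ref{thm:global}(1) gives an elementary filtration whose layers for $d\ge1$ are cycle spaces. We do not compare the two constructions.

Several of our tools are borrowed. Quot schemes are used to approximate the Hilbert--Chow map in \cite{GHJW}, following an idea of Kinjo. Twisting by larger and larger divisors goes back to Bifet, Ghione and Letizia \cite{BGL}. The contractibility of spaces of rational maps, and base change for colimits of proper schemes, are ideas of Gaitsgory \cite{Gai}. Splitting extensions by $\mathbb A^1$-homotopies is standard; see \cite{Bla}.

We work over $\C$ throughout. Over cycles that are not big, we compute the fibers of $p$ but give no closed formula for the total space.

\subsection{Outline}
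Section~\ref{sec:proof} proves Theorems~\ref{thm:fibers} and~\ref{thm:global}. Section~\ref{sec:betti} treats big cycles and tautological classes, and proves Theorem~\ref{thm:betti}. Section~\ref{sec:rank} proves Theorem~\ref{thm:rank} and determines when the cohomology in positive rank is tautological.

\section{The proof}\label{sec:proof}

\subsection{The Relative Picture}
We regard stacks as presheaves on affine $\C$-schemes of finite type. The homotopy type of a presheaf $\mathcal Y$ is
\[
|\mathcal Y|=\hocolim_{S\to\mathcal Y}S(\C).
\]
This functor preserves homotopy colimits and finite products. It gives the usual homotopy type on schemes and algebraic stacks \cite[\S3]{Bla}. It therefore turns $\mathbb A^1$-homotopies into homotopies. Since colimits of presheaves commute with base change, we have the following criterion.

\begin{itemize}
\item[($*$)] Let $\mathcal Y\to\mathcal Y'$ be a map such that $|\mathcal Y\times_{\mathcal Y'}S|\to|S|$ is a weak equivalence (resp.\ a homology equivalence) for every affine $S\to\mathcal Y'$. Then so is $|\mathcal Y|\to|\mathcal Y'|$, and this remains true after any base change.
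\end{itemize}

A \emph{family} is a coherent sheaf on $X\times S$ that is flat over $S$. A \emph{subfamily} is a subsheaf with flat quotient, or equivalently a map of families that is injective on every fiber. The fundamental cycles of a family define a morphism to the Chow variety after seminormalizing the base \cite{KM}, \cite[\S I.3]{Kol}. Seminormalization does not change the space of complex points, and we perform it without comment. Fundamental cycles are additive, so $p$ is a map of $E_\infty$-monoids. All our monoids have countably many components. We use the group completion theorem $H_*(M^{\rm gp})=H_*(M)[\pi_0M^{-1}]$ of \cite{MS}.

\begin{lemma}\label{lem:rees}
Consider the presheaf of families $E$ with a filtration $0=E_0\subset E_1\subset\dots\subset E_k=E$ by subfamilies. Passing to graded pieces is an $\mathbb A^1$-homotopy equivalence onto $\Coh(X)^k$, with inverse the direct sum. This remains true if we impose conditions on the graded pieces or fix some of them.
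\end{lemma}
\begin{proof}
The Rees sheaf $\sum_it^iE_i[t]\subset E[t]$ is a filtered family over $S\times\mathbb A^1$ with constant graded pieces. It restricts to $E$ at $t=1$ and to $\bigoplus E_i/E_{i-1}$ at $t=0$.
\end{proof}

In particular, classes in $\pi_0\M_d$ are additive in short exact sequences. By prime filtrations, each class is a sum of classes $[\sO_W(b)]$ with $W$ integral.

Put $\mathcal F_N=\bigoplus_{i=1}^N\sO(-i)^{\oplus N}$, and fix a coherent sheaf $T$, possibly zero. The projections $\mathcal F_{N+1}\to\mathcal F_N$ make the schemes $\Quot(\mathcal F_N\oplus T)$ into a direct system.

\begin{lemma}\label{lem:quot}
The map $\hocolim_N\Quot(\mathcal F_N\oplus T)\to\Coh(X)$ satisfies the hypothesis of $(*)$ for weak equivalences.
\end{lemma}
\begin{proof}
Let $E$ be a family over an affine $S$. The fiber of the $N$th term is the presheaf $U_N$ of surjections $\mathcal F_N\oplus T\to E$. For $N'\gg N$, choose a surjection $s_0$ onto $E$ from the summands of $\mathcal F_{N'}$ complementary to $\mathcal F_N$. The map $((1-t)s,ts_0)$ is surjective for all $t\in\mathbb A^1$ and $s\in U_N$. So $U_N\to U_{N'}$ is homotopic over $S$ to the composite of $U_N\to S$ with the section $s_0$. The claim follows.
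\end{proof}

A \emph{proper tower} over a separated scheme $S$ of finite type is a sequence $Y=(Y_1\to Y_2\to\cdots)$ of semi-simplicial proper $S$-schemes, each empty in large degrees. We write $|Y|$ for the homotopy colimit of their realizations. The following lemma is our base change statement.

\begin{lemma}\label{lem:vietoris}
Let $Y\to Y'$ be a map of proper towers over $S$. Suppose that $|Y_s|\to|Y'_s|$ is a homology equivalence for every $s\in S(\C)$. Then $|Y|\to|Y'|$ is an isomorphism on homology with coefficients in any local system $L$ of vector spaces on $S(\C)$. In particular, it is an integral homology equivalence.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the coefficient field, and let $f_N$, $f'_N$ be the maps from the realizations of $Y_N$, $Y'_N$ to $S(\C)$. Put
\[
K_N=\operatorname{cone}(Rf'_{N*}\Lambda\to Rf_{N*}\Lambda).
\]
These are algebraically constructible complexes in degrees $\ge-1$, and they form an inverse system. By proper base change, the stalk $\mathcal H^i(K_N)_s$ is dual to the finite-dimensional group $H_{i+1}(Y'_{N,s},Y_{N,s};\Lambda)$. The colimit of these groups over $N$ is zero.

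Fix $i$ and $N$. As $N'$ grows, the supports of the images of $\mathcal H^i(K_{N'})\to\mathcal H^i(K_N)$ form a decreasing sequence of constructible subsets of $S(\C)$ with empty intersection. Since $\C$ is uncountable, one of them is empty. Thus each system $(\mathcal H^i(K_N))_N$ is pro-zero. By the hypercohomology spectral sequence, so is $(H^i(S(\C),K_N\otimes L^\vee))_N$. These groups are dual to $H_{i+1}(Y'_N,Y_N;L)$, whose colimit therefore vanishes. The last assertion follows by taking all prime fields as coefficients.
\end{proof}

\subsection{Generic sections}
Let $Z$ be an integral projective variety of positive dimension. Fix $0\ne h\in H^0(\sO_Z(1))$, and put
\[
D_m=\sO_Z(-m)/h\,\sO_Z(-m-1)\qquad(m\ge0).
\]
For a family $A$ on $Z\times S$, let $I_m(A)\to S$ be the presheaf of maps $\sO_Z(-m)\to A$ that are injective on every fiber. Multiplication by $h$ gives maps $I_m(A)\to I_{m+1}(A)$.

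\begin{lemma}\label{lem:sections}
If $S$ is affine and $A$ has positive rank on every fiber, then $\hocolim_m|I_m(A)|\to|S|$ is a weak equivalence.
\end{lemma}
\begin{proof}
For $m\gg0$, the spaces $H^0(A_s(m))$ form a vector bundle on $S$, and $I_m(A)$ is open in it. Its complement in each fiber is the linear subspace of torsion sections. Choose $m_0$ with $A(m_0)$ globally generated. Each $A_s(m_0)$ then has a non-torsion section, so that subspace has codimension at least $c_m=h^0(\sO_Z(m-m_0))$.

An open subset of a vector bundle is a Serre microfibration over the base. A microfibration with $k$-connected fibers is $(k+1)$-connected \cite[Prop.~2.6]{GRW}. Hence $|I_m(A)|\to|S|$ is $(2c_m-1)$-connected. Finally, $c_m\to\infty$ because $\dim Z\ge1$.
\end{proof}

Let $R_r$ be the homotopy type of the stack of $\sO_Z$-modules of rank $r$.

\begin{proposition}\label{prop:telescope}
For $r\ge1$ there is a weak equivalence
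\[
\hocolim\big(R_{r-1}\xrightarrow{\oplus D_0}R_{r-1}\xrightarrow{\oplus D_1}\cdots\big)\xrightarrow{\ \sim\ }R_r,
\]
given on the $m$th term by adding $\sO_Z(-m)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:sections} and $(*)$, $R_r$ is the homotopy colimit of the spaces of pairs $(\sO_Z(-m)\hookrightarrow E)$ with $E$ of rank $r$. By Lemma~\ref{lem:rees}, the cokernel identifies each of these spaces with $R_{r-1}$, with inverse $F\mapsto\sO_Z(-m)\oplus F$. The cokernel of $(h,0)\colon\sO_Z(-m-1)\to\sO_Z(-m)\oplus F$ is $D_m\oplus F$. This identifies the transition maps.
\end{proof}

\begin{lemma}\label{lem:cofinal}
For every torsion $\sO_Z$-module $T$ and every $a\ge0$, the class $[T]$ divides $[D_a]+\dots+[D_c]$ in $\pi_0R_0$ for some $c$.
\end{lemma}
\begin{proof}
We first show that adding $[T]$ is surjective on $\pi_0R_1$. We may assume $T=\sO_W(b)$ with $W\subsetneq Z$ integral, and we induct on $\dim W$. Let $x\in\pi_0R_1$. For $m\gg0$ we can write $x=[\sO_Z(-m)]+y$ with $y\in\pi_0R_0$. Then
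\[
x=[\sO_W(-m)]+x_1,\qquad x_1=[I_W(-m)]+y\in\pi_0R_1.
\]
Embed $\sO_W(-m)$ in $\sO_W(b)$. The quotient $T'$ has smaller dimension, so $x_1=[T']+x_2$ for some $x_2$. Hence $x=[T]+x_2$.

Apply this to $x=[\sO_Z(-a)]$. We get $[\sO_Z(-a)]=[T]+y+[\sO_Z(-m)]$ for some $m>a$ and $y\in\pi_0R_0$. So $[D_a]+\dots+[D_{m-1}]$ and $[T]+y$, viewed in the $m$th term of Proposition~\ref{prop:telescope}, have the same image in $\pi_0R_1$. They become equal after adding $[D_m]+\dots+[D_c]$ for some $c$.
\end{proof}

\subsection{Homology of the Fibers}
Let $Z\subset X$ be a component of the $d$-cycle $z$, with $d\ge1$. Let $\Coh_z$ be the presheaf of families whose closed fibers have dimension at most $d$ and cycle $z$, so that $\N_z=|\Coh_z|$. Let $J_m\to\Coh_z$ parametrize subfamilies $s\colon\sO_Z(-m)\hookrightarrow E$. Transition maps are again given by $h$.

Lemma~\ref{lem:sections} does not apply directly, because $\mathcal Hom(\sO_Z,E)$ does not commute with base change. We get around this by replacing the sections with a proper tower.

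\begin{proposition}\label{prop:key}
The map $\hocolim_m|J_m|\to\N_z$ is a homology equivalence.
\end{proposition}
\begin{proof}
Let $Y_k\to\Coh_z$ parametrize chains of subfamilies
\[
A_0\subset A_1\subset\dots\subset A_k\subset E,
\]
where each $A_i$ is a family of $\sO_Z$-modules of rank one. These form a simplicial presheaf $Y_\bullet$. Let $Y_{m,k}$ parametrize such a chain together with a subfamily $s\colon\sO_Z(-m)\hookrightarrow A_0$. There are two forgetful maps,
\[
J_m\longleftarrow Y_{m,\bullet}\longrightarrow Y_\bullet .
\]
The fiber of the first over a point $(E,s)$ is the nerve of the poset of all $A$ containing the image of $s$. That image is the least element of the poset. So the first map is an objectwise equivalence after geometric realization. By Lemma~\ref{lem:sections} applied to $A_0$, the maps $\hocolim_mY_{m,k}\to Y_k$ satisfy the hypothesis of $(*)$.

Both statements are stable under base change. For every affine $S\to\Coh_z$ we therefore have, over $|S|$,
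\begin{equation}\label{eq:compare}
\hocolim_m|J_m\times_{\Coh_z}S|\simeq|Y_\bullet\times_{\Coh_z}S|.
\end{equation}

The presheaf $Y_k\times_{\Coh_z}S$ is a union of closed subschemes of flag Quot schemes. Indeed, being killed by the ideal of $Z$ is a closed condition on a family, and the rank is determined by the Hilbert polynomial. Enumerate the possible Hilbert polynomials. For each $N$, keep only the degrees $k\le N$ and the chains in which all $A_i$ have one of the first $N$ polynomials. This presents the right side of \eqref{eq:compare} as a proper tower over $S$.

To compute the fiber of this tower at a closed point, apply \eqref{eq:compare} to that point. If $E$ is the corresponding sheaf, the fiber is
\[
\hocolim_m|I_m(\mathcal Hom(\sO_Z,E))|.
\]
The generic point of $Z$ is an associated point of $E$, so $\mathcal Hom(\sO_Z,E)$ has positive rank on $Z$. The fiber is contractible by Lemma~\ref{lem:sections}. By Lemma~\ref{lem:vietoris}, both sides of \eqref{eq:compare} are homology equivalent to $|S|$. Now apply $(*)$.
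\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
As in Proposition~\ref{prop:telescope}, the cokernel gives equivalences $|J_m|\simeq\N_{z-Z}$, under which the transition maps add $D_m$. Proposition~\ref{prop:key} and Lemma~\ref{lem:cofinal} then give
\[
H_*(\N_z)=\varinjlim\big(H_*(\N_{z-Z}),\,\oplus D_m\big)=H_*(\N_{z-Z})[\Sigma_Z^{-1}].
\]
The map from the initial term adds $\sO_Z$ and is $H_*(\M_{d-1})$-linear. By prime filtrations, the monoids $\Sigma_{Z_i}$ generate $\Sigma_z$. Induction on $\sum m_i$ finishes the proof.
\end{proof}

\subsection{Passing to the total space}
Write $M=\M_{d-1}$. For an $M$-module $N$, let $N/M=B(N,M,*)$ be the bar construction.

\begin{proposition}\label{prop:quotient}
The map $\M_d/M\to\Chow_d(X)$ is an isomorphism on homology with coefficients in any local system of vector spaces on $\Chow_d(X)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:rees}, $\M_d/M$ is the realization of the simplicial presheaf of chains of surjections $E_0\to\dots\to E_k$ between families of dimension at most $d$, with kernels of dimension less than $d$. By Lemma~\ref{lem:quot}, we may add a surjection $\mathcal F_N\to E_0$ and pass to the colimit over $N$. Bound $k$ and the Hilbert polynomials as in the proof of Proposition~\ref{prop:key}. This gives a proper tower of flag Quot schemes over each $\Chow_{d,e}(X)$.

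The same two lemmas identify its fiber over $z$ with $\N_z/M$. With coefficients in a field $\Lambda$, there is a spectral sequence
\[
\operatorname{Tor}^{H_*(M)}(H_*(\N_z),\Lambda)\Rightarrow H_*(\N_z/M).
\]
By Theorem~\ref{thm:fibers}, $H_*(\N_z)$ is the localization of $H_*(M)$ at central elements that map to $1\in\Lambda$. It is flat, and the Tor groups reduce to $\Lambda$ in degree zero. So every fiber is acyclic, and Lemma~\ref{lem:vietoris} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
(1) The space $\M_d/M$ is the cofiber of $M\to\M_d$ in $E_\infty$-monoids. The homology equivalence of Proposition~\ref{prop:quotient} induces a homology equivalence of classifying spaces. These are connected $H$-spaces, so it is a weak equivalence. Thus $(\M_d/M)^{\rm gp}\simeq\cZ_d$. Group completion is a left adjoint and preserves cofibers, which proves (1).

(2) Put $N=p^{-1}(C)$, and let $T$ be a sheaf of dimension less than $d$. By Lemma~\ref{lem:quot}, the map $\oplus T\colon N\to N$ is modeled over each component of $C$ by a map of proper towers. This map is induced by $\Quot(\mathcal F_k)\to\Quot(\mathcal F_k\oplus T)$. On each fiber $\N_z$ it is a homology equivalence, by Theorem~\ref{thm:fibers} and the bigness of $z$. By Lemma~\ref{lem:vietoris}, $\pi_0M$ acts invertibly on $H_*(N)$.

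Since $H_*(G_{d-1})=H_*(M)[\pi_0M^{-1}]$ is flat over $H_*(M)$, the bar spectral sequence shows that
\[
N\to B(N,M,G_{d-1})
\]
is a homology equivalence. Its target is a principal $G_{d-1}$-fibration over $N/M$. It maps equivariantly to the principal fibration $G_d\to G_d/G_{d-1}\simeq\cZ_d$. Hence it is the pullback of $C\times^h_{\cZ_d}G_d\to C$ along $N/M\to C$. Comparing Serre spectral sequences by Proposition~\ref{prop:quotient}, with coefficients in each prime field, proves (2).
\end{proof}

\section{Betti numbers}\label{sec:betti}

\subsection{Big cycles}

\begin{lemma}\label{lem:big}
A nonzero effective $d$-cycle $z$, with $d\ge1$, is big in each of the following cases:
\begin{enumerate}
\item $d=1$ and $X$ is connected;
\item $X=\PP^n$;
\item $X$ is smooth and connected, and $z$ is an ample divisor.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to show that $[\sO_W(b)]$ divides an element of $\Sigma_z$ whenever $W$ is integral of dimension $j<d$. In case (1), $W$ is a point, and all points have the same class.

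(2) A linear projection degenerates $W$ flatly to a scheme supported on a linear subspace $L\cong\PP^j$. So $[\sO_W(b)]$ is a sum of classes $[\sO_V(c)]$ with $V\subset L$, and each of these divides $[\sO_L(c)]$. Choose a subvariety $W'$ of dimension $j$ in the support of $z$. The same degeneration shows that $[\sO_L(c)]$ divides $[\sO_{W'}(c)]\in\Sigma_z$, because all linear subspaces of dimension $j$ are translates of $L$.

(3) For $k\gg0$, choose $D\in|kz|$ containing $W$. Then choose a hypersurface section $H$ containing $W$ and no component of $D+z$. The members of $|kz|$ having no component in common with $H$ form a connected open set. Their intersections with $H$ form a flat family. Hence $[\sO_W(b)]$ divides $[\sO_{D\cap H}(b)]=[\sO_{kz\cap H}(b)]\in\Sigma_z$.
\end{proof}

\subsection{Tautological classes}
For the rest of this section, $X$ is smooth and connected of dimension $n$.

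\begin{lemma}\label{lem:K}
There is a natural equivalence $G_n\simeq K^{\rm sst}(X)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:rees}, the map from the bar construction of $\Coh(X)$ to its Waldhausen $S_\bullet$-construction is an $\mathbb A^1$-homotopy equivalence in each degree. So $G_n$ is the homotopy type of the presheaf sending $S$ to the $K$-theory space of the exact category of families on $X\times S$. Since $X$ is smooth, each family has a finite resolution by vector bundles. By Quillen's resolution theorem, this presheaf is $S\mapsto K(X\times S)$. Its homotopy type is $K^{\rm sst}(X)$ by \cite[Thm.~2.3]{AH}.
\end{proof}

Let $K^{\rm top}(X)$ be the space of continuous maps $X(\C)\to\Z\times BU$. The tautological classes are pulled back along $G_d\to G_n\to K^{\rm top}(X)$. On $K^{\rm top}(X)$ they form the dual of $\pi_{>0}\otimes\Q$, by the Chern character isomorphism. They are additive under direct sum. They are therefore primitive, and invariant under translation between components.

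For a group-like $E_\infty$-space $G$ with identity component $G^0$, the Milnor--Moore theorem gives
\[
H_*(G^0,\Q)=\Sym(\pi_{>0}G\otimes\Q).
\]
When this has finite type, the cohomology ring is free on its primitive elements.

\begin{proposition}\label{prop:primitive}
Suppose that $d=1$, or that $X=\PP^n$ and $1\le d\le n$.
\begin{enumerate}
\item The Hilbert polynomial identifies $\pi_0G_{d-1}$ with the group of integer-valued polynomials of degree less than $d$.
\item $H^*(G^0_{d-1},\Q)$ is freely generated by tautological classes. Its Poincar\'e series is the infinite product in Theorem~\ref{thm:betti}.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $d=1$. Localizing \eqref{eq:points} at the class of a point gives $\pi_0G_0=\Z$ and
\[
H_*(G^0_0,\Q)=\Sym\widetilde H_*(X\times B\Gm,\Q).
\]
This gives the Poincar\'e series. It also shows that restriction to $\Coh_1(X)=X\times B\Gm$ identifies the primitive classes with $\widetilde H^*(X\times B\Gm,\Q)$. On this stack the universal sheaf is $\sO_\Delta\boxtimes L$, where $L$ is the universal line bundle. Its Chern character is $\Delta_*(\operatorname{td}(X)^{-1})\,e^{c_1(L)}$. The K\"unneth components of this class span $H^*(X,\Q)[c_1(L)]$. So tautological classes span the primitives.

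Let $X=\PP^n$. By Lawson's theorem \cite{Law},
\[
\cZ_j\simeq\prod_{a=0}^{n-j}K(\Z,2a).
\]
Since $\pi_1\cZ_j=0$ and $\pi_0\cZ_j=\Z$ is the degree, Theorem~\ref{thm:global}(1) gives part (1) by induction.

The groups $\pi_*G_0\otimes\Q$ lie in even degrees. So the long exact sequences of Theorem~\ref{thm:global}(1) break rationally into short exact sequences. This has two consequences. First, $\pi_*G_{d-1}\otimes\Q$ is the sum of $\pi_*G_0\otimes\Q$ and the groups $\pi_*\cZ_j\otimes\Q$ for $1\le j<d$, which gives the stated product. Second, $\pi_*G_{d-1}\otimes\Q$ injects into $\pi_*G_n\otimes\Q$. By the projective bundle formula,
\begin{equation}\label{eq:Pn}
G_n\simeq K^{\rm sst}(\PP^n)\simeq K^{\rm top}(\PP^n)\simeq(\Z\times BU)^{n+1}.
\end{equation}
Tautological classes thus span the dual of $\pi_{>0}G_{d-1}\otimes\Q$, which is the space of primitives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
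All cycles in $C=\Chow_{d,e}(X)$ are big by Lemma~\ref{lem:big}. By Theorem~\ref{thm:global}(2), $\Coh_P(X)$ has the cohomology of the part of $C\times^h_{\cZ_d}G_d$ with Hilbert polynomial $P$. By Proposition~\ref{prop:primitive}(1), this part is a fibration over $C$ whose fibers are translates of $G^0_{d-1}$.

Choose tautological classes that freely generate $H^*(G^0_{d-1},\Q)$. They are defined on the total space. By translation invariance, they freely generate the cohomology of every fiber. The Leray--Hirsch theorem finishes the proof.
\end{proof}

\section{A homotopical variant in positive rank}\label{sec:rank}
Now let $X$ be integral of dimension $n\ge1$. We use the spaces $R_r$ for $Z=X$, so that $R_0=\M_{n-1}$ and $\M_n=\coprod_rR_r$. The homological statement follows from Section~\ref{sec:proof}, and the remaining point is to control the fundamental group.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
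By Proposition~\ref{prop:telescope} and Lemma~\ref{lem:cofinal}, $R_1$ is the telescope of the monoid $R_0$ along a cofinal sequence. For a homotopy commutative monoid, the map from such a telescope to the group completion is acyclic \cite{MS,RW}. So we have an acyclic map $R_1\to G_{n-1}$.

We claim that the fundamental groups of $R_1$ are abelian. Let $\gamma,\delta\in\pi_1(R_0,F)$ for a torsion sheaf $F$. The loops $\gamma\oplus F$ and $F\oplus\gamma$ are conjugate by the loop that exchanges the summands of $F\oplus F$. That loop comes from the simply connected space $|B\mathrm{GL}_2|$, so it is trivial. Thus $\gamma\oplus F=F\oplus\gamma$, and this commutes with $\delta\oplus F$. So adding $F$ has abelian image on $\pi_1(R_0,F)$. By Lemma~\ref{lem:cofinal}, a long enough composite of transition maps factors through adding $F$. This proves the claim.

An acyclic map from a space with abelian fundamental groups is a weak equivalence. Hence $R_1\simeq G_{n-1}$, and the components of $R_1$ are simple spaces. Adding a torsion sheaf is invertible on $H_*(R_1)=H_*(R_0)[\pi_0R_0^{-1}]$. It is therefore a weak equivalence of $R_1$.

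Suppose that torsion sheaves act by weak equivalences on $R_{r-1}$, where $r\ge2$. By Proposition~\ref{prop:telescope}, adding $\sO(-m)$ is a weak equivalence $R_{r-1}\to R_r$ for every $m\ge0$. It commutes up to homotopy with adding torsion sheaves, so these act by weak equivalences on $R_r$ too. By induction, both statements hold for all $r\ge2$, and every $R_r$ with $r\ge1$ has simple components.

A sheaf $F$ of rank $\rho$ has class $\rho[\sO(-m)]+[T]$ for some $m\ge0$ and some torsion sheaf $T$. So adding $F$ is a weak equivalence $R_r\to R_{r+\rho}$ whenever $r\ge1$. The rank $r$ part of $H_*(G_n)=H_*(\M_n)[\pi_0\M_n^{-1}]$ is then $H_*(R_r)$. The map from $R_r$ to the rank $r$ part of $G_n$ is thus a homology equivalence between spaces with simple components. It is therefore a weak equivalence. The last assertion of the theorem is Lemma~\ref{lem:K}.
\end{proof}

Let $L^qH^j(X)$ denote the morphic cohomology of Friedlander and Lawson. For smooth projective $X$, the Chern character gives isomorphisms
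\[
K^{\rm sst}_i(X)\otimes\Q\cong\bigoplus_qL^qH^{2q-i}(X)\otimes\Q,
\]
compatible with the topological Chern character \cite[Thm.~4.7]{FW}.

\begin{corollary}
Let $X$ be a smooth connected projective variety of positive dimension. Let $\mathcal Y$ be a connected component of $\Coh(X)$ of positive rank. Then
\[
H_*(\mathcal Y,\Q)\cong\Sym\Big(\bigoplus_{i>0}\bigoplus_qL^qH^{2q-i}(X)\otimes\Q\Big),
\]
with the summand indexed by $i$ in degree $i$. Tautological classes generate $H^*(\mathcal Y,\Q)$ if and only if the maps
\[
L^qH^j(X)\otimes\Q\to H^j(X,\Q)\qquad(j<2q)
\]
are injective. If these maps are bijective, the K\"unneth components with respect to a basis of $H^*(X,\Q)$ are free generators.
\end{corollary}
\begin{proof}
The formula follows from Theorem~\ref{thm:rank} and the Milnor--Moore theorem. The maps in question make up
\[
\pi_{>0}K^{\rm sst}(X)\otimes\Q\to\pi_{>0}K^{\rm top}(X)\otimes\Q.
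\]
If this map is injective, the cohomology has finite type and tautological classes span its primitive elements. If it is bijective, they form a basis of the primitives. A nonzero element of its kernel gives a nonzero spherical homology class. This class pairs to zero with all tautological classes and with all products of classes of positive degree, so tautological classes cannot generate.
\end{proof}

For curves and surfaces, $K^{\rm sst}_i(X)\to\pi_iK^{\rm top}(X)$ is an isomorphism for $i>0$ \cite[\S3]{FHW}. For curves the corollary recovers Heinloth's theorem in positive rank. For surfaces it gives the Poincar\'e series stated in the introduction. For $\PP^n$, Theorem~\ref{thm:rank} and \eqref{eq:Pn} give $\Coh_P(\PP^n)\simeq BU^{n+1}$.

\end{document}
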